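\documentclass[a4paper,10pt]{amsart}
\usepackage[british]{babel}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[On the decay required in John's theorem]{On the decay of the initial data required in John's theorem on the formation of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of F.~John, small non-zero data of compact support never launch a global classical solution of a genuinely non-linear, strictly hyperbolic system in one space dimension. We determine how far compact support can be relaxed. If the size of the data is measured by $\sup(1+|x|)^\mu(|u_0|+|u_0'|)$, the conclusion holds for all such systems exactly when $\mu\geq1$. It fails if the size is measured in a Sobolev space $H^k$. For each $k$, we construct a genuinely non-linear system of four conservation laws with quadratic flux which has a non-zero global $C^k$ solution decaying like $(t+|x|)^{-1}$. In this solution, four oscillating waves absorb one another by resonance before any of them can break.
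\end{abstract}

\maketitle

\section{Introduction}

Small solutions of genuinely non-linear hyperbolic systems in one space dimension tend to become singular. For two equations, this was shown by Lax \cite{Lax}. For any number of equations, John \cite{John} proved that all non-zero data which are supported in a given interval and are small in $C^2$ lead to a singularity. Liu \cite{Liu} admitted linearly degenerate fields, H\"ormander \cite{Hor} found the asymptotic lifespan, and Christodoulou and Perez \cite{CP} described the solution up to the final time in characteristic coordinates.

In these works, compact support ensures that waves of different families separate. The hypothesis has been weakened several times. For data of the form $\epsilon\psi$, with $\psi$ fixed and $\epsilon\to0$, Li, Zhou and Kong \cite{LZK2} treated profiles which, together with their derivative, decay like $|x|^{-\mu}$ with $\mu>1$. Kong \cite{Kong} treated a class of profiles with $\mu=1$, and Dai \cite{Dai} treated integrable profiles of finite total variation. For a single wave equation, where Riemann invariants are available, see also Sugiyama and Yamanoi \cite{SY}. This leaves the question of whether a rate of decay is needed at all. In particular, do all non-zero data which are small in a Sobolev space lead to a singularity?

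There is reason for doubt. When the total variation is not small, three families of waves can interact resonantly. The asymptotic equations for this were derived by Majda and Rosales \cite{MR}, and justified on finite intervals of the slow time by Joly, M\'etivier and Rauch \cite{JMR}. Pego \cite{Pego} found periodic solutions of the asymptotic equations which do not break. The possibility that resonance prevents shocks altogether is discussed by Hunter and Smothers \cite{HS}. For the Euler equations, Chen and Young \cite{CY} gave shock-free examples, and Temple and Young \cite{TY} constructed periodic sound waves. Those examples rely on the entropy field, which is linearly degenerate. We know of no earlier non-zero global solution with small data vanishing at infinity for a system in which every field is genuinely non-linear.

We show that a rate of decay is needed, and that the critical rate is $|x|^{-1}$. On the one hand, John's conclusion holds for every system if the data are small, have small variation on each dyadic interval, and decay like some power. The total variation may be infinite, and the smallness required does not depend on the profile. On the other hand, the conclusion fails for every weight $(1+|x|)^\mu$ with $\mu<1$, and in every space $H^k$. The system in the counterexample depends on $k$.

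The first result rests on the positivity of the inverse density of characteristics. For a global solution, this limits the compression present at any given time, and thereby prevents the variation from accumulating over many scales. The second rests on an explicit rational solution of a system of four resonant amplitude equations. We show that it survives a weak genuine non-linearity if one coefficient of the flux is adjusted, and we then correct it to an exact solution.

Section~\ref{sec:prelim} fixes the setting and states the results. Section~\ref{sec:blowup} proves the non-existence of global solutions under critical decay. In Section~\ref{sec:profile} we construct a self-similar oscillating profile, and in Section~\ref{sec:solution} a solution asymptotic to it. The last two sections are independent of Section~\ref{sec:blowup}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Cauchy problem}\label{sub:cauchy}

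Let $A$ be a smooth $(N\times N)$-matrix function on a neighbourhood of $0\in\R^N$, and consider
\begin{equation}\label{eq:cp}
 \partial_tu+A(u)\partial_xu=0,\qquad u(x,0)=u_0(x).
\end{equation}
We assume that the system is \emph{strictly hyperbolic}: $A$ has real eigenvalues $\lambda_1<\dots<\lambda_N$. Let $r_i$ and $l_i$ be dual bases of right and left eigenvectors, and put $c_{ij}=\nabla\lambda_i\cdot r_j$. We also assume that the system is \emph{genuinely non-linear}: $c_{ii}(0)\neq0$ for every $i$.

For the general system we use the normalised coordinates of \cite{LZK1}. If $s\mapsto R_k(s)$ is the integral curve of $r_k$ through $0$, they are given by the local inverse of $(s_1,\dots,s_N)\mapsto\sum_kR_k(s_k)$. In them, the standard basis vector $e_k$ is a $k$th right eigenvector at each point $se_k$. Scaling $l_i$ so that $l_i(u)e_i=1$, and reversing coordinates if necessary, we have
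\begin{equation}\label{eq:normal}
 l_i(se_k)\,e_k=\delta_{ik},\qquad c_{ii}(0)>0 .
\end{equation}
We write $|u|=\max_i|u_i|$. We fix a closed ball $\mathcal B$ around $0$ on which all $c_{ii}$ are positive and the ranges of the $\lambda_i$ are disjoint, and put $\Lambda=1+\max_i\max_{\mathcal B}|\lambda_i|$.

\subsection{Characteristic coordinates (cf.~\cite{John,Hor,CP})}

Let $u$ be a $C^1$ solution with values in $\mathcal B$. Set
\[
 w_i=l_i(u)\partial_xu,\qquad Q=\sum_{j\neq k}|w_jw_k|,\qquad \mathcal D_i=\partial_t+\lambda_i(u)\partial_x .
\]
Then $\mathcal D_iu=\sum_{j\ne i}(\lambda_i-\lambda_j)w_jr_j$. In particular $l_i(u)\mathcal D_iu=0$, and hence
\begin{equation}\label{eq:Dui}
 |\mathcal D_iu_i|=\bigl|(l_i(0)-l_i(u))\mathcal D_iu\bigr|\leq C|u|\,|\mathcal D_iu| .
\end{equation}

Fix $i$ and a time $t_0$, and let $X(y,t)$ be the $i$th characteristic with $X(y,t_0)=y$. The inverse density of characteristics $\rho=\partial_yX$ is positive as long as the solution is $C^1$. Put $v=\rho w_i$. In the coordinates $(y,t)$, John's equations take the form used in \cite{CP}:
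\begin{equation}\label{eq:rhov}
 \partial_t\rho=c_{ii}v+\rho\sum_{j\neq i}c_{ij}w_j,\qquad |\partial_tv|\leq C\rho\,Q .
\end{equation}
The first equation is the $y$-derivative of $\partial_tX=\lambda_i$. For the second, note that the pull-back of the one-form $l_i$ by $u$ is $v\,dy$. Taking the exterior derivative, which is legitimate for $C^1$ maps, gives
\[
 \partial_tv=\rho\sum_{j,k}(\lambda_i-\lambda_j)w_jw_k\,dl_i(r_j,r_k),
\]
and the terms with $j=k$ vanish. In the original coordinates, it follows that
\begin{equation}\label{eq:absw}
 \bigl|\,\partial_t|w_i|+\partial_x(\lambda_i|w_i|)\,\bigr|\leq CQ
\end{equation}
in the sense of distributions.

\subsection{A system of four conservation laws}

For real parameters $\gamma$ and $\delta$, define
\begin{equation}\label{eq:q}
\begin{aligned}
 q_1(u)&=\gamma u_1^2+2u_2(u_3-u_4), &\qquad q_3(u)&=\gamma u_3^2+(8+\delta)u_1u_2,\\
 q_2(u)&=\gamma u_2^2+2u_1(u_4-u_3), & q_4(u)&=\gamma u_4^2+(8-\delta)u_1u_2,
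\end{aligned}
\end{equation}
and consider
\begin{equation}\label{eq:four}
\begin{aligned}
 \partial_tu_1+2\,\partial_xu_1&=-5\,\partial_xq_1(u), &\qquad \partial_tu_3-3\,\partial_xu_3&=5\,\partial_xq_3(u),\\
 \partial_tu_2-\tfrac12\partial_xu_2&=\tfrac54\,\partial_xq_2(u), & \partial_tu_4+\tfrac13\partial_xu_4&=-\tfrac59\,\partial_xq_4(u).
\end{aligned}
\end{equation}
Here the components are not ordered by speed. The matrix $A(0)=\operatorname{diag}(2,-\frac12,-3,\frac13)$ has distinct eigenvalues. The derivative at $0$ of the $i$th eigenvalue in the direction $e_i$ is $\partial_{u_i}A_{ii}(0)$, which is a non-zero multiple of $\gamma$. Thus, for $\gamma\neq0$, the system is strictly hyperbolic and genuinely non-linear near $0$.

\subsection{Statement of results}

\begin{theorem}\label{thm:blowup}
Let \eqref{eq:cp} be strictly hyperbolic and genuinely non-linear, and let $\nu\in(0,1]$. There is $\varepsilon>0$, depending only on $A$ and $\nu$, with the following property. Suppose that $u_0\in C^1(\R)$ satisfies $u_0(x)=O(|x|^{-\nu})$ as $|x|\to\infty$, and
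\begin{equation}\label{eq:small}
 \sup_{x}|u_0(x)|+\sup_{R\geq1}\int_{R\leq1+|x|\leq2R}|u_0'(x)|\,dx\leq\varepsilon .
\end{equation}
If \eqref{eq:cp} has a $C^1$ solution on $\R\times[0,\infty)$, then $u_0\equiv0$.
\end{theorem}

\begin{theorem}\label{thm:global}
Let $k\geq2$ be an integer. For every sufficiently small $\gamma>0$, depending on $k$, there are $\delta=O(\gamma)$, $T\geq1$ and a solution
\[
 u\in C^k\bigl(\R\times[T,\infty)\bigr)\cap C\bigl([T,\infty);H^k(\R)\bigr)
\]
of \eqref{eq:four} such that $u(\cdot,t)\not\equiv0$ for all $t\geq T$, and
\begin{equation}\label{eq:decay}
 \sum_{j=0}^k|\partial_x^ju(x,t)|\leq\frac{C}{t+|x|}.
\end{equation}
\end{theorem}

\begin{corollary}
Say that John's theorem holds for a norm if, for every strictly hyperbolic and genuinely non-linear system, no non-zero $C^1$ data which are sufficiently small in that norm have a $C^1$ solution on $\R\times[0,\infty)$.
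\begin{enumerate}
\item[(i)] For $\mu\geq0$, John's theorem holds for the norm $\sup_x(1+|x|)^\mu(|u_0|+|u_0'|)$ if and only if $\mu\geq1$.
\item[(ii)] John's theorem does not hold for the norm of $H^k(\R)$, for any $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $\mu\geq1$, apply Theorem~\ref{thm:blowup} with $\nu=1$. For the negative statements, take $u_0=u(\cdot,t)$ from Theorem~\ref{thm:global} with $t$ large. By \eqref{eq:decay}, its weighted norm is $O(t^{\mu-1})$ if $\mu<1$, and its $H^k$ norm is $O(t^{-1/2})$.
\end{proof}

\subsection{Some notation}

Until the end of Section~\ref{sec:blowup}, $C$ and $c$ denote positive constants depending only on $A$. Constants which may also depend on $u_0$ and $\nu$ are written $C_*$. In Sections~\ref{sec:profile} and~\ref{sec:solution}, $\T=\R/2\pi\mathbb Z$, the symbol $\norm{\cdot}_n$ denotes the $C^n$ norm, and constants may depend on the number of derivatives involved.

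\subsection{A reminder on the interaction estimate}

We need a local form of the $L^1$ estimates of Glimm \cite{Glimm} and Schatzman \cite{Sch}; see also \cite{Zhou,Dai}.

\begin{lemma}\label{lem:local}
Let $u$ be a $C^1$ solution on the closed triangle $\Delta$ with base $I\times\{t_0\}$ whose sides move inwards with speed $\Lambda$. If
\[
 \eta=\sup_I|u(\cdot,t_0)|+\int_I|\partial_xu(x,t_0)|\,dx
\]
is smaller than a constant depending only on $A$, then
\[
 \sup_\Delta|u|\leq2\sup_I|u(\cdot,t_0)|,\qquad \iint_\Delta Q\,dx\,dt\leq C\eta^2 ,
\]
and $\int|w_j|\,dt\leq C\eta$ along every arc of an $i$th characteristic in $\Delta$, for $j\neq i$.
\end{lemma}

\begin{proof}
Consider a part $\Delta\cap\{t\leq t_1\}$ on which $u\in\mathcal B$ and $\iint Q\leq\eta$. All characteristics leave $\Delta$ through its sides. Hence \eqref{eq:absw} gives $\int|w_j|\,dx\leq C\eta$ on each horizontal section. Integrating \eqref{eq:absw} over the region to the left of a characteristic arc gives the bound along that arc, because $|\lambda_i-\lambda_j|\geq c$.

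On each horizontal section, put
\[
 G(t)=\sum_{j<k}\iint_{x<x'}|w_k(x,t)|\,|w_j(x',t)|\,dx\,dx' .
\]
By \eqref{eq:absw}, $G'\leq(-c+C\eta)\int Q\,dx$. Thus $\iint Q\leq CG(t_0)\leq C\eta^2$. Finally, integrating \eqref{eq:Dui} from the base gives $\sup|u|\leq\sup_I|u|+C\eta\sup|u|$. For small $\eta$, both assumptions are improved, and the lemma follows by continuity in $t_1$.
\end{proof}

\section{Non-existence of global solutions under critical decay}\label{sec:blowup}

In this section we prove Theorem~\ref{thm:blowup}. Its hypotheses are preserved, up to a constant factor, on passing to normalised coordinates. We translate time so that the data are given at $t=1$, and we assume that $u$ is a $C^1$ solution for all $t\geq1$.

\subsection{The exterior region}

If $R\geq2\Lambda t$, the segment $[R,2R]\times\{t\}$ lies in the triangle with base $[R/2,5R/2]\times\{1\}$. Lemma~\ref{lem:local} applies to this triangle with $\eta\leq C\varepsilon$, and likewise for negative $x$. By the lemma and the bound on horizontal sections in its proof,
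\begin{equation}\label{eq:ext}
\begin{aligned}
 |u(x,t)|&\leq\min\{2\varepsilon,\;C_*|x|^{-\nu}\} &&\text{for }|x|\geq2\Lambda t,\\
 \int_{R\leq|x|\leq2R}|\partial_xu(x,t)|\,dx&\leq C\varepsilon &&\text{for }R\geq2\Lambda t .
\end{aligned}
\end{equation}

\subsection{The bound on the variation}

Let
\[
 V(t)=\int_{|x|\leq2\Lambda t}|\partial_xu(x,t)|\,dx .
\]
The data on which $V(t)$ depends may have variation of order $\varepsilon\log t$. We claim that, nevertheless,
\begin{equation}\label{eq:V}
 V(t)\leq C\varepsilon\quad\text{and}\quad\sup_x|u(x,t)|\leq C\varepsilon\qquad\text{for all }t\geq1 .
\end{equation}
The second bound follows from the first and \eqref{eq:ext}, and keeps $u$ in $\mathcal B$ during the continuity argument below.

Suppose that $V(t_0)$ is less than a small constant depending only on $A$, and let $t_1=t_0/\varepsilon$. By \eqref{eq:ext}, Lemma~\ref{lem:local} applies to the triangle with base $\{|x|\leq5\Lambda t_1\}\times\{t_0\}$, with
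\[
 \eta\leq C\bigl(V(t_0)+\varepsilon\log(1/\varepsilon)\bigr).
\]
The $i$th characteristics starting from $|y|\leq2\Lambda t_0$ stay in this triangle up to time $t_1$. By \eqref{eq:rhov}, on $[t_0,t_1]$ we have
\[
 v(y,t)\leq w_i(y,t_0)+m(y),\qquad m(y)=C\int_{t_0}^{t_1}\rho\,Q\,dt .
\]
Since $\rho\,dy=dx$, the integral of $m$ over $|y|\leq2\Lambda t_0$ is at most $C\eta^2$.

The integrating factor $E=\exp(-\int_{t_0}^t\sum_{j\neq i}c_{ij}w_j\,dt)$ lies in $[\frac12,2]$, and $\partial_t(E\rho)=Ec_{ii}v$. If $w_i(y,t_0)+m(y)=-\beta<0$, it follows that
\[
 0<(E\rho)(y,t_1)\leq1-c\beta(t_1-t_0).
\]
Hence the negative part of $w_i$ satisfies $w_i^-(y,t_0)\leq m(y)+C\varepsilon/t_0$, and
\[
 \int_{|x|\leq2\Lambda t_0}w_i^-\,dx\leq C(\eta^2+\varepsilon).
\]
On the other hand, $w_i=\partial_xu_i+O(|u||\partial_xu|)$. By \eqref{eq:ext}, the integral of $w_i$ itself over this interval is therefore $O(\varepsilon+\eta^2)$. Since $|w_i|=w_i+2w_i^-$ and $\varepsilon\log^2(1/\varepsilon)\leq1$, we obtain
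\[
 V(t_0)\leq C\bigl(\varepsilon+V(t_0)^2\bigr).
\]
As $V$ is continuous and $V(1)\leq C\varepsilon$, this proves \eqref{eq:V}.

By \eqref{eq:ext} and \eqref{eq:V}, the variation of $u(\cdot,t)$ on any interval of length $4\Lambda t$ is at most $C\varepsilon$. Lemma~\ref{lem:local} then shows that, along every $i$th characteristic,
\begin{equation}\label{eq:along}
 \int_t^{2t}|\mathcal D_iu|\,d\tau\leq C\varepsilon\qquad(t\geq1).
\end{equation}

\subsection{The separation of the waves}

Choose numbers $\sigma_k$ strictly between the ranges of $\lambda_k$ and $\lambda_{k+1}$ on $\mathcal B$, and put $\sigma_0=-\infty$, $\sigma_N=\infty$. Let $\Sigma_k=\{\sigma_{k-1}t\leq x\leq\sigma_kt\}$, and let
\[
 b(t)=\max_k\ \sup_{x:\,(x,t)\in\Sigma_k}|u-u_ke_k| .
\]
We claim that, along every $i$th characteristic,
\begin{equation}\label{eq:osc}
 |u_i(\tau)-u_i(t)|\leq C\varepsilon\sup_{[t,2t]}b\qquad(t\leq\tau\leq2t).
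\end{equation}
Indeed, in $\Sigma_k$ consider $p=l_i(u_ke_k)\,u$. By \eqref{eq:normal} and $l_i(u)\mathcal D_iu=0$,
\begin{align*}
 p-u_i&=\bigl(l_i(u_ke_k)-l_i(0)\bigr)(u-u_ke_k),\\
 \mathcal D_ip&=\bigl(l_i(u_ke_k)-l_i(u)\bigr)\mathcal D_iu+(\partial_{u_k}l_i)(u_ke_k)\,(u-u_ke_k)\,\mathcal D_iu_k .
\end{align*}
Thus $|p-u_i|\leq C\varepsilon b$ and $|\mathcal D_ip|\leq Cb\,|\mathcal D_iu|$. The characteristic crosses each ray $x=\sigma_kt$ at most once, so \eqref{eq:osc} follows from \eqref{eq:along}.

Now let $(x,t)\in\Sigma_k$ and $i\neq k$, so that $|x-\lambda_i(0)t|\geq ct$. Follow the $i$th characteristic $X$ through this point backwards. By \eqref{eq:V}, we have $|X(\tau)-\lambda_i(0)\tau|\geq ct/2$ for $1\leq\tau\leq t$. There is therefore an integer $n$, depending only on $A$, such that $|X(\tau)|\geq2\Lambda\tau$ at $\tau=2^{-n}t$, provided $t\geq2^n$. From \eqref{eq:ext} and \eqref{eq:osc},
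\[
 b(t)\leq C_*t^{-\nu}+C\varepsilon\sup_{[2^{-n}t,\,t]}b\qquad(t\geq2^n).
\]
Multiply by $t^\nu$, take the supremum over a bounded time interval, and absorb the last term. For small $\varepsilon$ this gives
\begin{equation}\label{eq:b}
 b(t)\leq C_*t^{-\nu}\qquad(t\geq1).
\end{equation}

\subsection{The vanishing of the solution}

Let $X(y,t)$ be the $i$th characteristic starting from $(y,1)$. By \eqref{eq:osc} and \eqref{eq:b}, there is a number $P(y)$ such that
\begin{equation}\label{eq:P}
 |u_i(X(y,t),t)-P(y)|\leq C_*t^{-\nu},
\end{equation}
uniformly in $y$. Taking $t=|y|/(4\Lambda)$ and using \eqref{eq:ext}, we see that $P(y)\to0$ as $|y|\to\infty$.

The characteristic eventually stays in $\Sigma_i$. Hence $u\to P(y)e_i$ along it, and $X(y,t)/t\to\lambda_i(P(y)e_i)$. Characteristics of one family do not cross, so this limit is non-decreasing in $y$. It tends to $\lambda_i(0)$ at both ends of the line, and is therefore constant. By genuine non-linearity, $P\equiv0$. Thus \eqref{eq:P} shows that $a(t)=\sup_x|u(x,t)|$ is at most $C_*t^{-\nu}$.

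Finally, \eqref{eq:Dui} and \eqref{eq:along} give $\sup_{[t,2t]}a\leq a(2t)+C\varepsilon\sup_{[t,2t]}a$. Consequently, for every integer $n\geq1$,
\[
 a(1)\leq(1-C\varepsilon)^{-n}a(2^n)\leq C_*\bigl(2^\nu(1-C\varepsilon)\bigr)^{-n}.
\]
If $2^\nu(1-C\varepsilon)>1$, we conclude that $a(1)=0$. This proves Theorem~\ref{thm:blowup}.

\section{A self-similar oscillating profile}\label{sec:profile}

From now on we consider only the system \eqref{eq:four}, in the variables in which it is written.

\subsection{Adapted coordinates}

Define
\begin{gather*}
 y_1=2t-x,\qquad y_2=t+2x,\qquad y_3=y_1+y_2,\qquad y_4=y_1-y_2,\\
 D_1=\partial_2,\qquad D_2=\partial_1,\qquad D_3=\partial_1-\partial_2,\qquad D_4=\partial_1+\partial_2,
\end{gather*}
where $\partial_1,\partial_2$ refer to the coordinates $(y_1,y_2)$. Then $D_iy_i=0$. The numbers $\kappa_i=\partial_xy_i$ are $-1,2,1,-3$. The linear operator in the $i$th equation of \eqref{eq:four} is $5D_i/|\kappa_i|$, so the system reads
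\begin{equation}\label{eq:Dform}
 D_iu_i=\kappa_i^{-1}\partial_xq_i(u),\qquad i=1,\dots,4 .
\end{equation}

Write $(y_1,y_2)=r(\cos\varphi,\sin\varphi)$. The half-plane $t\geq0$ corresponds to
\[
 \varphi\in J=[\varphi_*-\tfrac\pi2,\varphi_*+\tfrac\pi2],\qquad\varphi_*=\arctan\tfrac12 .
\]
In $J$, the function $y_i$ vanishes only at the interior point $\varphi_i$, where
\[
 \varphi_1=\tfrac\pi2,\qquad\varphi_2=0,\qquad\varphi_3=-\tfrac\pi4,\qquad\varphi_4=\tfrac\pi4 .
\]
As a radial variable we use
\[
 h=4t+\sqrt{t^2+x^2},
\]
which is comparable to $t+|x|$. All four speeds are less than $4$ in modulus, so $d_i=D_ih$ is a smooth positive function of $\varphi\in J$.

The function $\xi_i=y_i/h$ depends only on $\varphi$, and $D_i\xi_i=-d_i\xi_i/h$. Its derivative is therefore non-zero for $\varphi\neq\varphi_i$, and its zero at $\varphi_i$ is simple. Hence $\xi_i$ is a coordinate on $J$. With $Z_i=\xi_i\,\partial/\partial\xi_i$, we have
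\begin{equation}\label{eq:hom}
 D_i\bigl(h^{-m}W(\varphi)\bigr)=-d_i\,h^{-m-1}(m+Z_i)W\qquad(m\in\mathbb C).
\end{equation}

\subsection{The profile equation}

We use the two-scale formalism of resonant geometric optics \cite{MR,JMR}. Let $(\theta_1,\theta_2)\in\T^2$ be additional variables, and put $\theta_3=\theta_1+\theta_2$, $\theta_4=\theta_1-\theta_2$. Let $D_i^\theta$ and $\partial_x^\theta$ be obtained from $D_i$ and $\partial_x=-\partial_1+2\partial_2$ by replacing $\partial_j$ with $\partial/\partial\theta_j$. For a function $\mathbf u(x,t,\theta_1,\theta_2)$, set
\begin{equation}\label{eq:calP}
 \mathcal P_i(\mathbf u)=(D_i+D_i^\theta)\mathbf u_i-\kappa_i^{-1}(\partial_x+\partial_x^\theta)q_i(\mathbf u).
\end{equation}
After the substitution $\theta_j=y_j$, this is the error in \eqref{eq:Dform}.

The flow of $D_i^\theta$ has period $2\pi$, and its orbits are the level sets of $\theta_i$. Let $E_i$ be the average over this flow. Then $E_iF$ depends on the torus variables only through $\theta_i$, and $\kappa_i^{-1}E_i\partial_x^\theta F=\partial_\theta E_iF$, where $\partial_\theta$ is the derivative in that single variable.

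By a \emph{profile} we mean a function $U=(U_1,\dots,U_4)$ of $(\varphi,\theta)\in J\times\T$. We regard $U_i$ as a function on $J\times\T^2$ by setting $\theta=\theta_i$, so that $D_i^\theta U_i=0$. Write $q_i(\cdot,\cdot)$ for the symmetric bilinear form of $q_i$, and $q_i^0$ for $q_i$ with $\gamma=0$. Define
\[
 S^\delta_i(U,V)=-d_i^{-1}\partial_\theta E_i\,q_i^0(U,V),\qquad b_i=2\gamma U_i/d_i .
\]
The dependence on $\delta$ is affine, and we write $S^\delta=S^0+\delta\dot S$. By \eqref{eq:hom}, the coefficient of $h^{-2}$ in $E_i\mathcal P_i(h^{-1}U)$ vanishes if and only if
\begin{equation}\label{eq:profile}
 (1+Z_i+b_i\partial_\theta)U_i=S_i^\delta(U,U),\qquad i=1,\dots,4 .
\end{equation}

Each product $u_ju_l$ in $q_i^0$ has $\{i,j,l\}=\{1,2,3\}$ or $\{1,2,4\}$. Hence $E_i(U_jV_l)$ is the mean over $\omega\in\T$ of $U_j(\varphi,\omega)V_l(\varphi,\pm\theta\pm\omega)$, for a suitable choice of signs. In such a convolution, derivatives in $\theta$ can be placed on either factor. Since $n+2\leq2n$ for $n\geq2$, we get, for $|\delta|\leq1$,
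\begin{equation}\label{eq:smoothing}
 \norm{S^\delta(U,V)}_n+\norm{\partial_\theta S^\delta(U,V)}_n\leq C\norm U_n\norm V_n\qquad(n\geq2),
\end{equation}
and the same bound for $\dot S$.

\subsection{An explicit solution for $\gamma=\delta=0$}

Let $\gamma=0$ and $h^{-1}U_i=A_i\sin\theta$, where $A_i(y_1,y_2)$ is homogeneous of degree $-1$. We have
\begin{gather*}
 E_1(\sin\theta_2\sin\theta_3)=-E_1(\sin\theta_2\sin\theta_4)=\tfrac12\cos\theta_1,\\
 E_2(\sin\theta_1\sin\theta_3)=E_2(\sin\theta_1\sin\theta_4)=\tfrac12\cos\theta_2,\\
 \sin\theta_1\sin\theta_2=\tfrac12\cos\theta_4-\tfrac12\cos\theta_3 .
\end{gather*}
Thus \eqref{eq:profile} becomes
\begin{equation}\label{eq:amp}
\begin{aligned}
 \partial_2A_1&=-A_2(A_3+A_4), &\qquad(\partial_1-\partial_2)A_3&=(4+\tfrac\delta2)A_1A_2,\\
 \partial_1A_2&=-A_1(A_4-A_3), &(\partial_1+\partial_2)A_4&=-(4-\tfrac\delta2)A_1A_2 .
\end{aligned}
\end{equation}
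This pattern of couplings is that of the known four-wave system associated with the root system $B_2$ (see \cite{GKV}); we shall not use its integrability. Differentiation shows that, for $\delta=0$, a solution is
\begin{equation}\label{eq:explicit}
 A_1=\frac{y_1}{r^2},\qquad A_2=\frac{y_2}{r^2},\qquad A_3=\frac{y_1-y_2}{r^2},\qquad A_4=\frac{y_1+y_2}{r^2}.
\end{equation}
We denote the corresponding profile by $U^0$. What matters is that it is smooth on all of $J\times\T$, so that the amplitudes decay in every direction of the half-plane.

\subsection{The transport operators}

\begin{lemma}\label{lem:transport}
Let $K\geq1$, and let $b$ be a real profile with $\norm b_K$ sufficiently small. For $\operatorname{Re}m\geq1$ and $1\leq n\leq K$, the equations
\[
 (m+Z_i+b_i\partial_\theta)W_i=F_i,\qquad F\in C^n,
\]
have a unique $C^1$ solution $W=R^b(m)F$. The operator $R^b(m)$ is bounded on $C^n$, with norm at most $C/\operatorname{Re}m$, and depends holomorphically on $m$.
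\end{lemma}

\begin{proof}
The flow of $-(Z_i+b_i\partial_\theta)$ is $\Phi_\tau(\xi_i,\theta)=(e^{-\tau}\xi_i,\Theta)$, where $\partial_\tau\Theta=-b_i(e^{-\tau}\xi_i,\Theta)$. It maps $J\times\T$ into itself for $\tau\geq0$. By Gronwall's lemma and induction, the derivatives of $\Theta$ of orders $1$ to $K$ are bounded by $C\exp(C\norm b_K\tau)\leq Ce^{\tau/(2K)}$. Thus $\norm{F_i\circ\Phi_\tau}_n\leq Ce^{\tau/2}\norm{F_i}_n$. Integration along the flow shows that the only solution is
\[
 W_i=\int_0^\infty e^{-m\tau}F_i\circ\Phi_\tau\,d\tau ,
\]
and the assertions follow.
\end{proof}

The integral also defines $R^b(m)$ on $C^0$. For two such profiles $b,b'$, and the same $m$,
\begin{equation}\label{eq:resolvent}
 R^b-R^{b'}=R^b\,(b'-b)\,\partial_\theta R^{b'}\qquad\text{on }C^1 .
\end{equation}
Products of profiles are taken componentwise. The operator $R^0$ commutes with $\partial_\theta$, and $R^b$ preserves oddness in $\theta$ if $b$ is odd. Define
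\[
 B(m)V=2R^0(m)S^0(U^0,V).
\]

\begin{lemma}\label{lem:compact}
For $n\geq2$ and $\operatorname{Re}m\geq1$, the operator $B(m)^2$ is compact on $C^n$.
\end{lemma}

\begin{proof}
Since $U^0$ contains only the harmonics $e^{\pm \mathrm i\theta}$, the operator $B(m)$ annihilates all other harmonics. On the coefficients of each of these two, it acts as a matrix with zero diagonal and with entries $R_ig_{ij}$. Here $g_{ij}$ is smooth on $J$, and $R_i=(m+Z_i)^{-1}$ acts on $C^n(J)$. It suffices to show that $R_igR_j$ is compact for $i\neq j$ and smooth $g$.

Choose a smooth $\chi$ which equals $0$ near $\varphi_j$ and $1$ near $\varphi_i$. By its defining equation, $R_j$ gains a derivative away from $\varphi_j$, so $\chi R_j$ is compact. Similarly, $R_i(1-\chi)F$ vanishes on a fixed neighbourhood of $\varphi_i$ and gains a derivative elsewhere, so $R_i(1-\chi)$ is compact. Now write $g=g\chi+(1-\chi)g$.
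\end{proof}

\subsection{The linearisation at the explicit solution}

Let $\mathcal X_n$ be the space of real $C^n$ profiles which are odd in $\theta$. In the rest of this section, $R^b=R^b(1)$.

\begin{lemma}\label{lem:onto}
For $n\geq2$, the operator
\[
 \mathcal L:\mathcal X_n\times\R\to\mathcal X_n,\qquad\mathcal L(V,\delta)=V-B(1)V-\delta R^0\dot S(U^0,U^0),
\]
is onto and has a one-dimensional kernel.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:compact}, $I-sB(1)$ is Fredholm for $0\leq s\leq1$, and so has index zero. Hence $\mathcal L$ has index one. It suffices to show that its kernel has dimension at most one.

Let $(V,\delta)$ be in the kernel. Then $V$ contains only the first harmonic, so $h^{-1}V_i=r^{-1}a_i(\varphi)\sin\theta$. The functions $a_i/r$ and the number $\delta$ solve the linearisation of \eqref{eq:amp} at \eqref{eq:explicit}. Put $a_\pm=a_4\pm a_3$ and
\begin{gather*}
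 \alpha=a_1\cos\varphi,\qquad\beta=a_2\sin\varphi,\\
 \Gamma=a_+\cos\varphi-a_-\sin\varphi,\qquad\zeta=a_-\cos\varphi-a_+\sin\varphi .
\end{gather*}
For any $a(\varphi)$, we have $r^2\partial_1(a/r)=-(a\sin\varphi)'$ and $r^2\partial_2(a/r)=(a\cos\varphi)'$. Using the equations for $A_1$ and $A_2$, and the difference and the sum of those for $A_4$ and $A_3$, we obtain
\begin{equation}\label{eq:lin}
\begin{aligned}
 \alpha'&=-2a_2\cos\varphi-a_+\sin\varphi, &\qquad\Gamma'&=-8(a_1\sin\varphi+a_2\cos\varphi),\\
 \beta'&=2a_1\sin\varphi+a_-\cos\varphi, &\zeta'&=\delta\sin\varphi\cos\varphi .
\end{aligned}
\end{equation}
In particular, $\zeta=\zeta_0-\frac\delta4\cos2\varphi$ for a constant $\zeta_0$. Define
\[
 I_1=4(\alpha\cos^2\varphi+\beta\sin^2\varphi)-\Gamma\cos2\varphi,\qquad I_2=\tfrac14\Gamma-(\alpha+\beta)\cos2\varphi .
\]
Substitution of \eqref{eq:lin} gives
\begin{equation}\label{eq:integrals}
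 I_1'=0,\qquad I_2'=-\zeta\cos2\varphi .
\end{equation}

We evaluate these quantities in the four characteristic directions. From $\beta(0)=0$, $\alpha(\frac\pi2)=0$ and $\Gamma(\pm\frac\pi4)=\mp\zeta(\pm\frac\pi4)$, we find
\[
 I_2(0)=-\tfrac14I_1,\qquad I_2(\tfrac\pi2)=\tfrac14I_1,\qquad I_2(\pm\tfrac\pi4)=\mp\tfrac14\zeta_0 .
\]
Integrating \eqref{eq:integrals} from $\frac\pi4$ to $0$ and to $\frac\pi2$ gives
\[
 0=I_2(0)+I_2(\tfrac\pi2)=2I_2(\tfrac\pi4)+\int_0^{\pi/2}\zeta\,|\cos2\varphi|\,d\varphi=-\tfrac12\zeta_0+\zeta_0 .
\]
Hence $\zeta_0=0$. Next,
\[
 0=I_2(\tfrac\pi4)-I_2(-\tfrac\pi4)=\frac\delta4\int_{-\pi/4}^{\pi/4}\cos^22\varphi\,d\varphi ,
\]
so $\delta=0$. It follows that $\zeta$, $I_2$ and $I_1$ vanish identically. At $\varphi=\frac\pi6$, the quantities $\alpha,\beta,\Gamma,\zeta$ are linear coordinates for $(a_1,\dots,a_4)$, and $\zeta=I_1=I_2=0$ are three independent conditions. Thus $a(\frac\pi6)$ lies on a fixed line.

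It remains to see that $a(\frac\pi6)=0$ implies $a\equiv0$. Write $V_i=v_i(\varphi)\sin\theta$. As $\delta=0$, the equations have the form $(\xi_iv_i)'=\sum_{j\neq i}m_{ij}v_j$ with smooth $m_{ij}$. Uniqueness is standard away from the points $\varphi_i$. Suppose that all components vanish at $\varphi_i$, and let $\mathfrak m$ be the maximum of $|v|$ on $|\varphi-\varphi_i|\leq\epsilon$. Integration gives $|v_j|\leq C\epsilon\mathfrak m$ there for $j\neq i$. The $i$th equation then gives $|v_i|\leq C\epsilon\mathfrak m$ as well. Hence $\mathfrak m=0$ for small $\epsilon$, and the vanishing of $v$ propagates across each $\varphi_i$.
\end{proof}

The kernels for different $n$ are nested, and so coincide. Choose a point evaluation which does not vanish on this common kernel, and restrict $\mathcal L$ to the null space of that evaluation. The inverse $\mathcal L^+$ of the restriction is a right inverse of $\mathcal L$ which is bounded for every $n\geq2$.

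\subsection{The profile for $\gamma>0$}

\begin{proposition}\label{prop:profile}
Let $K\geq4$. For all sufficiently small $\gamma>0$, there are $\delta\in\R$ and a solution $U\in\mathcal X_K$ of \eqref{eq:profile} with $\norm{U-U^0}_K+|\delta|\leq C_K\gamma$.
\end{proposition}

\begin{proof}
Put $U=U^0+V$. Equation \eqref{eq:profile} states that $U=R^bS^\delta(U,U)$, where $b_i=2\gamma U_i/d_i$. By \eqref{eq:resolvent} and $U^0=R^0S^0(U^0,U^0)$, this is equivalent to $\mathcal L(V,\delta)=\mathcal N(V,\delta)$, where
\[
 \mathcal N(V,\delta)=-R^b\,b\,R^0\partial_\theta S^\delta(U,U)+R^0\bigl(S^\delta(V,V)+2\delta\dot S(U^0,V)\bigr).
\]
Consider the ball $\norm V_{K+1}+|\delta|\leq\epsilon\leq1$ in $\mathcal X_{K+1}\times\R$. On it, \eqref{eq:smoothing} and Lemma~\ref{lem:transport} give
\[
 \norm{\mathcal N(V,\delta)}_{K+1}\leq C(\gamma+\epsilon^2).
\]
For two points of this ball we also have
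\[
 \norm{\mathcal N(V,\delta)-\mathcal N(V',\delta')}_2\leq C(\gamma+\epsilon)\bigl(\norm{V-V'}_2+|\delta-\delta'|\bigr).
\]
Here the difference $R^b-R^{b'}$ is estimated by \eqref{eq:resolvent}. This costs one derivative of $bR^0\partial_\theta S^\delta(U,U)$, which is bounded in $C^3$.

Take $\epsilon=C'\gamma$, with $C'$ large and then $\gamma$ small. The map $\mathcal L^+\mathcal N$ preserves the ball and is a contraction for the norm of $\mathcal X_2\times\R$. Its iterates converge in that norm and, by interpolation, in $\mathcal X_K\times\R$. The limit is the required solution.
\end{proof}

\section{The global solution}\label{sec:solution}

Fix $k\geq2$. Let $M\geq4$ be an integer, to be chosen below in terms of $k$ alone, and put $K=2M+k+2$. Let $U$ and $\delta$ be given by Proposition~\ref{prop:profile}. We take $\gamma$ so small that $\gamma$, $|\delta|$ and $\norm{U-U^0}_K$ are at most one.

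An \emph{expression of order $m$ and class $C^n$} is a finite sum of terms $h^{-m}(\log h)^jW$, with integers $j\geq0$ and $W\in C^n(J\times\T^2;\R^4)$. It is of \emph{profile type} if every $W$ is a profile. A derivative in $x$ or $t$ raises the order by one, while a derivative in the torus variables preserves it. Each lowers the class by one.

\subsection{The equation for the correctors}

\begin{lemma}\label{lem:corrector}
Let $\gamma$ be sufficiently small, depending on $K$. Let $m\geq2$ and $2\leq n\leq K-1$. For every expression $F$ of profile type, order $m+1$ and class $C^n$, there is an expression $V$ of profile type, order $m$ and class $C^n$ such that
\begin{equation}\label{eq:corrector}
 D_iV_i-2h^{-1}\partial_\theta E_i\,q_i(U,V)=F_i,\qquad i=1,\dots,4 .
\end{equation}
\end{lemma}

\begin{proof}
For $V=h^{-z}W$, with $W$ a complex profile and $\operatorname{Re}z>1$, the left-hand side equals
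\[
 -d_ih^{-z-1}(z+Z_i+b_i\partial_\theta)\bigl(L(z)W\bigr)_i ,
\]
where
\[
 L(z)W=W+R^b(z)\bigl((\partial_\theta b)W-2S^\delta(U,W)\bigr).
\]
By Proposition~\ref{prop:profile}, \eqref{eq:smoothing} and \eqref{eq:resolvent}, we have $L(z)=I-B(z)+O(\gamma)$ in the operator norm on $C^n$, uniformly in $z$. The operators $B(z)$ are uniformly bounded. Hence both products of $L(z)$ with $I+B(z)$ have the form $I+O(\gamma)-B(z)^2$. By Lemma~\ref{lem:compact}, $L(z)$ is Fredholm for small $\gamma$. By Lemma~\ref{lem:transport}, it is holomorphic in $z$ and invertible for large $\operatorname{Re}z$.

The analytic Fredholm theorem \cite{GS} states that a holomorphic family of Fredholm operators on a connected open set, invertible at one point, has a meromorphic inverse. Thus $L(z)^{-1}$ is meromorphic on $\operatorname{Re}z>1$.

By linearity, we may assume that $F_i=-d_ih^{-m-1}(\log h)^jG_i$ with $G$ a real $C^n$ profile. Put $W(z)=L(z)^{-1}R^b(z)G$. Then $h^{-z}W(z)$ solves \eqref{eq:corrector} with right-hand side $-d_ih^{-z-1}G_i$. Therefore the real part of
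\[
 \operatorname*{Res}_{z=m}\ \frac{(-1)^jj!}{(z-m)^{j+1}}\,h^{-z}W(z)
\]
is a solution of the required form.
\end{proof}

\subsection{The approximate solution}

We construct functions $\mathbf u^m$, for $2\leq m\leq M$, with the following properties. The difference $\mathbf u^m-h^{-1}U$ is a finite sum of expressions of order at least $2$ and class $C^{K-2m+4}$. The error $\mathcal P(\mathbf u^m)$ is a finite sum of expressions of order at least $m$. Its part $F$ of order $m$ satisfies $E_iF_i=0$ for every $i$.

By \eqref{eq:profile}, we can take $\mathbf u^2=h^{-1}U$. Suppose that $\mathbf u^m$ has been constructed. Let $\Psi^i_\tau$ be the flow of $D_i^\theta$, and put
\[
 W_i=-\frac1{2\pi}\int_0^{2\pi}\tau\,F_i\circ\Psi^i_\tau\,d\tau .
\]
Integration by parts gives $D_i^\theta W_i=-F_i$, because $E_iF_i=0$. All other contributions of $W$ to \eqref{eq:calP} have order at least $m+1$. Thus $\mathcal P(\mathbf u^m+W)$ begins at order $m+1$. Let $F'$ be its part of that order.

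Let $V$ solve \eqref{eq:corrector} with right-hand side $-E_iF'_i$, and put $\mathbf u^{m+1}=\mathbf u^m+W+V$. Since $D_i^\theta V_i=0$, no error of order $m$ is created. The error of order $m+1$ becomes
\[
 F_i'+D_iV_i-2\kappa_i^{-1}h^{-1}\partial_x^\theta q_i(U,V),
\]
whose average under $E_i$ is zero. The remaining new terms have order at least $m+2$, because $m\geq2$. One derivative is lost in forming $W$ and another in forming $V$. This completes the induction.

Let $u^a$ be obtained from $\mathbf u^M$ by substituting $\theta_j=y_j$. Write \eqref{eq:four} as $\partial_tu+A(u)\partial_xu=0$, where $A(u)=A(0)+A'u$ is affine in $u$, and put
\[
 f=\partial_tu^a+A(u^a)\partial_xu^a,\qquad s=k+1 .
\]
For all sufficiently large $t$, we then have
\begin{equation}\label{eq:approx}
 \sum_{j\leq s+1}|\partial_x^ju^a|\leq\frac{C_0}h,\qquad\sum_{j\leq s}|\partial_x^jf|\leq h^{-M+1/2}.
\end{equation}
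The constant $C_0$ depends only on $k$. Indeed, $\norm U_{k+2}\leq\norm{U^0}_{k+2}+1$, and the correctors and their derivatives are $o(h^{-1})$. The choice of $M$ and $\gamma$ affects only the time from which \eqref{eq:approx} holds.

\subsection{The remainder}

We solve backwards from a sequence of times tending to infinity, a procedure familiar from dispersive equations \cite{Merle}. Put $u=u^a+z/h$. Then \eqref{eq:four} is equivalent to
\begin{equation}\label{eq:z}
 \partial_tz+A(u)\partial_xz=h^{-1}\bigl(\partial_th+\partial_xh\,A(u)\bigr)z-(A'z)\,\partial_xu^a-hf .
\end{equation}
The matrix $H(u)=\sum_il_i(u)^{\mathsf T}l_i(u)$ is positive definite, and $HA$ is symmetric. It is defined on a ball around $0$, with bounds which are uniform for $|\gamma|,|\delta|\leq1$.

We use the local theory of symmetrisable hyperbolic systems \cite{Kato,Majda}. For $s\geq2$, it gives a unique solution in $C_tH^s\cap C^1_tH^{s-1}$, in either direction of time. The solution continues as long as its $H^s$ norm is bounded and $u$ stays in a compact subset of that ball.

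Let $z_n$ be the solution of \eqref{eq:z} with $z_n(\cdot,n)=0$, considered for $T\leq t\leq n$, where $T$ is large. Define
\[
 \mathcal E(t)^2=\sum_{j=0}^s\int_\R H(u)\partial_x^jz_n\cdot\partial_x^jz_n\,dx .
\]
Suppose that $\norm{z_n}_{H^s}\leq1$. Then $\norm{z_n/h}_{H^s}\leq C/t$. Together with \eqref{eq:approx} and the equation, this gives $|u|+|\partial_xu|+|\partial_tu|\leq C/t$, and $\mathcal E$ is comparable to $\norm{z_n}_{H^s}$. The Leibniz rule and the Sobolev inequality give
\[
 \bigl\lVert[\partial_x^j,A(u)]\partial_xz_n\bigr\rVert_{L^2}\leq\frac Ct\norm{z_n}_{H^s}\qquad(j\leq s).
\]
The first two terms on the right of \eqref{eq:z} obey the same bound in $H^s$, and $\norm{hf}_{H^s}\leq Ct^{2-M}$. The energy estimate therefore reads
\begin{equation}\label{eq:energy}
 |\mathcal E'|\leq\frac{C_1}t\,\mathcal E+C_1t^{2-M},
\end{equation}
where $C_1$ depends only on $k$.

We now fix $M\geq C_1+4$. This determines $K$, and hence how small $\gamma$ must be. By \eqref{eq:energy},
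\[
 \mathcal E(t)\leq C_1\int_t^n(\tau/t)^{C_1}\tau^{2-M}\,d\tau\leq C_1t^{3-M}\leq\frac{C_1}t .
\]
For $T$ large, independently of $n$, this improves the assumption $\norm{z_n}_{H^s}\leq1$. Thus $z_n$ exists on $[T,n]$ and satisfies $\norm{z_n(\cdot,t)}_{H^s}\leq C/t$. By \eqref{eq:z}, $\partial_tz_n$ is bounded in $H^{s-1}$.

By the Arzel\`a--Ascoli theorem and interpolation, a subsequence converges locally uniformly on $\R\times[T,\infty)$, together with its $x$-derivatives up to order $k=s-1$. The limit $z$ solves \eqref{eq:z}, and $|\partial_x^jz|\leq C/t$ for $j\leq k$. Hence $u=u^a+z/h$ solves \eqref{eq:four} and satisfies \eqref{eq:decay}. The equation shows that $u\in C^k$, and dominated convergence shows that $u\in C([T,\infty);H^k)$.

It remains to see that $u$ is not zero. Uniformly in $x$, we have
\[
 h\,u_1(x,t)-U_1(\varphi,y_1)\to0\qquad(t\to\infty).
\]
For $0\leq x\leq2\pi$, the angle $\varphi$ tends to $\varphi_*$, while $y_1$ runs through a full period. By \eqref{eq:explicit}, $U_1^0(\varphi_*,\cdot)\not\equiv0$, and the same is true of $U_1(\varphi_*,\cdot)$ for small $\gamma$. Thus $u(\cdot,t)\not\equiv0$ for all large $t$. Increasing $T$ if necessary, we obtain Theorem~\ref{thm:global}.

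\subsection{A few words about the scope of the example}

The construction gives any prescribed finite regularity, with $\gamma$ depending on that regularity. We do not obtain a $C^\infty$ solution. The speeds are chosen in resonance, and $\delta$ is tuned to $\gamma$, so no claim is made about generic systems.

Moreover, the system has no entropy with positive definite Hessian at $0$. After subtracting its affine part, the integral of such an entropy would be conserved and comparable to $\norm{u(\cdot,t)}_{L^2}^2$, which is positive and tends to zero. Our results do not decide whether non-zero global solutions with small Sobolev data exist for genuinely non-linear systems with such an entropy, or for systems of three equations.

\end{document}
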